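\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\title[Jarn\'ik's law on self-similar sets]{Jarn\'ik's zero--infinity law, exact approximation and large exponents on self-similar sets in $\R^d$}
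\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\R^d$ be a strongly irreducible self-similar set of dimension $\delta$ satisfying the open set condition. For every non-increasing function $\psi$ and every gauge $f$ whose exponent is close enough to $\delta$, we prove that the $\psi$-approximable points of $K$ have zero or full Hausdorff $f$-measure according as
\[
\sum_{q\ge1}q^\delta\psi(q)^{d-\delta}f(\psi(q)/q)
\]
converges or diverges. When $\sum\psi(q)^d<\infty$, the same law holds for the points of exact order $\psi$. We also prove that the $\tau$-approximable points of any missing-digit set in $\R^d$ have dimension at most $(d+o(1))/(1+\tau)$ as $\tau\to\infty$. This is asymptotically sharp for the Sierpi\'nski carpet. For the middle-third Cantor set, it is a step towards the large-exponent case of the Bugeaud--Durand conjecture.
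\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge1$. We use $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the corresponding distance to $\Z^d$. Given a non-increasing function $\psi:\N\to(0,\infty)$, put
\[
W_d(\psi):=\{\bx\in\R^d:\|q\bx\|<\psi(q)\text{ for infinitely many }q\in\N\}.
\]
The points of \emph{exact order} $\psi$ are those of
\[
E_d(\psi):=W_d(\psi)\setminus\bigcup_{0<c<1}W_d(c\psi).
\]
For $\psi(q)=q^{-\tau}$ we abbreviate $W_d(\psi)$ to $W_d(\tau)$.

In the ambient space, the size of $W_d(\psi)$ is described by Jarn\'ik's theorem \cite{Jarnik}. Under regularity assumptions, its Hausdorff $f$-measure is zero or infinite according as $\sum q^df(\psi(q)/q)$ converges or diverges. The formula $\hdim W_d(\tau)=(d+1)/(1+\tau)$ for $\tau\ge1/d$ is one consequence. The theorem gives no lower bound for $E_d(\psi)$, because the series does not distinguish $\psi$ from $c\psi$. The size of $E_1(\psi)$ was studied by Bugeaud \cite{Bugeaud} and by Bugeaud and Moreira \cite{BM}, and the dimension of $E_d(\psi)$ was found by Bandi and de Saxc\'e \cite{BS}. See also \cite{TTWW} for Hausdorff measures.

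A question of Mahler led to the search for the corresponding theory on a self-similar set $K$ of dimension $\delta$. After work of Weiss \cite{Weiss}, Kleinbock, Lindenstrauss and Weiss \cite{KLW}, Khalil and Luethi \cite{KL}, Yu \cite{Yu} and others, the analogue of Khintchine's theorem was proved by B\'enard, He and Zhang \cite{BHZ1,BHZ}. For the middle-third Cantor set $K_{1/3}$, where $\delta=\log2/\log3$, Bugeaud and Durand \cite{BD} conjectured that
\begin{equation}\label{eq:BD}
\hdim(K_{1/3}\cap W_1(\tau))=\max\Big\{\delta+\frac2{1+\tau}-1,\ \frac{\delta}{1+\tau}\Big\}\qquad(\tau>1).
\end{equation}
The second term is a lower bound by a theorem of Levesley, Salp and Velani \cite{LSV}. Following results in \cite{Yu,CVY,Chen,HL1}, Y.~He and Liao \cite{HL2} treated all strongly irreducible self-similar sets with the open set condition. They showed that, for $\tau>1/d$ close to $1/d$,
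\begin{equation}\label{eq:HL}
\hdim(K\cap W_d(\tau))=s(\tau):=\delta+\frac{d+1}{1+\tau}-d,
\end{equation}
and that the Hausdorff measure in this dimension is infinite.

Our first result is Jarn\'ik's law itself for these sets. It contains both \eqref{eq:HL} and Khintchine's theorem for $\cH^\delta|_K$, and asks only that $\psi$ be monotone.

\begin{theorem}\label{t:jarnik}
Let $K\subset\R^d$ be the attractor of a finite strongly irreducible system of contracting similarities satisfying the open set condition, and let $\delta=\hdim K$. There is $\varepsilon_K\in(0,\delta)$ with the following property. Let $f:(0,\infty)\to(0,\infty)$ be such that
\begin{equation}\label{eq:gauge}
r^{-\delta}f(r)\text{ is non-increasing},\qquad r^{-\delta+\varepsilon_K}f(r)\text{ is non-decreasing}.
\end{equation}
Let $\psi:\N\to(0,\infty)$ be non-increasing, and set
\[
S(\psi,f):=\sum_{q=1}^\infty q^\delta\psi(q)^{d-\delta}f\Big(\frac{\psi(q)}q\Big).
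\]
Then
\[
\cH^f(K\cap W_d(\psi))=
\begin{cases}0,&S(\psi,f)<\infty,\\ \cH^f(K),&S(\psi,f)=\infty.\end{cases}
\]
\end{theorem}

The new part of the divergence case is deduced from a stronger statement.

\begin{theorem}\label{t:exact}
Let $K$, $f$ and $\psi$ be as in Theorem~\ref{t:jarnik}. If $\sum_q\psi(q)^d<\infty$ and $S(\psi,f)=\infty$, then
\[
\cH^f(K\cap E_d(\psi))=\infty.
\]
\end{theorem}

Only the values of $f$ near $0$ matter. Taking $f(r)=r^{s(\tau)}$, we see that the theorem of He and Liao remains true for the points of exact order $q^{-\tau}$. The results also separate sets which all have dimension $\delta$. For instance, let $\psi(q)=q^{-1/d}(\log 2q)^{-a}$ with $a>1/d$, and let $f(r)=r^\delta(\log(1/r))^t$ near $0$, with $t\ge0$. Then $K\cap W_d(\psi)$ and $K\cap E_d(\psi)$ have $\cH^f$-measure zero if $t<ad-1$, and infinite measure if $t\ge ad-1$.

Some restriction like \eqref{eq:gauge} is necessary, because the second term of \eqref{eq:BD} dominates for large $\tau$. In that range the classical upper bound is $2\delta/(1+\tau)$; see \cite{Weiss,PV,BD}. The counting estimates behind \eqref{eq:HL} lower the numerator by a small unspecified amount. Those of \cite{Yu,CVY} give explicit savings under a Fourier condition that excludes $K_{1/3}$. Our third result applies to any restriction on digits, however mild.

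\begin{theorem}\label{t:large}
Let $b\ge2$ be an integer, and let $E$ be a proper closed subset of $\T^d=\R^d/\Z^d$ with $bE\subset E$. There is $C>0$ such that, for all sufficiently large $\tau$,
\[
\hdim(E\cap W_d(\tau))\le\frac{d+C/\log\tau}{1+\tau}.
\]
\end{theorem}

For $K_{1/3}$, this lowers the numerator from $2\delta=1.26\ldots$ to $1+o(1)$. For missing-digit sets of dimension close to $1$, it lowers the numerator from nearly $2$ to nearly the conjectured value $\delta$. The standard Sierpi\'nski carpet and the right-angled Sierpi\'nski gasket contain $[0,1]\times\{0\}$, so for these two sets we obtain
\[
\lim_{\tau\to\infty}(1+\tau)\hdim(K\cap W_2(\tau))=2.
\]

We do not prove the conjecture \eqref{eq:BD}. The constant $\varepsilon_K$ is not explicit, and for large $\tau$ a gap remains between the numerators $\log2/\log3$ and $1$.

\subsection{New ingredients}
The argument of \cite{HL2} finds enough Hausdorff content in a single range $Q\le q<2Q$. For a general divergent series the contribution of each range may tend to zero, so many ranges have to be used together. For exact order, we must also exclude all competing rational points.

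We handle both difficulties by keeping only the points that have \emph{exactly one} approximation with a large denominator. A correlation estimate (Lemma~\ref{l:pair}) shows that little mass is lost, even when the approximating sets have polynomially small measure. The sets retained for different ranges are disjoint, and this yields a Frostman bound for their union that is uniform in the number of ranges (Lemma~\ref{l:frostman}). We then build a measure on the set of exact order as a limit in a Frostman norm. This last step is modelled on Kaufman's construction \cite{Kaufman}, which uses a Fourier norm.

The deep input is the equidistribution theorem of \cite{BHZ}. From \cite{HL2} we take two ideas: discarding the branches that lie high in the cusp, and using the simplex lemma at small scales.

Theorem~\ref{t:large} has a separate, elementary proof. As in \cite{Yu,CVY}, we count rational points by Fourier expansion and the divisor bound; compare the small-bias sequences of \cite{AGHP}. Instead of a measure on $E$, we expand the square of an elementary symmetric polynomial along the orbit. Its Fourier $\ell^1$ norm is a very small power of the denominator.

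\subsection{Notation}
The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meaning. Implied constants may always depend on the iterated function system. Any further dependence is stated.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects standard facts. Section~\ref{s:branches} transfers equidistribution to most branches of $K$, and Section~\ref{s:counting} derives the counting estimates. Theorems~\ref{t:jarnik} and~\ref{t:exact} are proved in Section~\ref{s:proof}, and Theorem~\ref{t:large} in Section~\ref{s:large}.

\section{Preliminaries}\label{s:prelim}

\subsection{Self-similar sets}
Let $\phi_i(\bx)=\rho_iO_i\bx+\mathbf b_i$, $i\in\Lambda$, be the maps generating $K$, where $0<\rho_i<1$ and $O_i$ is orthogonal. Strong irreducibility means that the maps preserve no non-empty finite union of proper affine subspaces. For a word $\omega=i_1\cdots i_k$, possibly empty, write
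\[
\phi_\omega(\bx):=\phi_{i_1}\circ\cdots\circ\phi_{i_k}(\bx)=\rho_\omega O_\omega\bx+\mathbf b_\omega,\qquad K_\omega:=\phi_\omega(K).
\]
Let $\Sigma=\Lambda^\N$, let $\pi:\Sigma\to K$ be the coding map, and let $[\omega]\subset\Sigma$ be the cylinder of $\omega$. Since $\sum_i\rho_i^\delta=1$, there is a Bernoulli measure $\PP$ on $\Sigma$ with $\PP[\omega]=\rho_\omega^\delta$. The measure $\mu:=\pi_*\PP$ is the normalized restriction of $\cH^\delta$ to $K$, and $0<\cH^\delta(K)<\infty$ \cite{Hut}. With $\mu_\omega:=(\phi_\omega)_*\mu$, we have $\PP(\pi^{-1}A\mid[\omega])=\mu_\omega(A)$.

For $0<r\le1$, let $\cS(r)$ consist of the words $\omega$ with $\rho_\omega\le r$ that have no proper prefix with this property. Their cylinders partition $\Sigma$, and $\rho_\omega\asymp r$. By the open set condition, a set of diameter $r$ meets $O(1)$ of the sets $K_\omega$ with $\omega\in\cS(r)$.

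By \cite[Theorem 2.3]{KLW}, there is $0<\alpha\le\min\{1,\delta\}$ such that, for every affine hyperplane $L$ and every $r>0$, the $r$-neighbourhood $L^{(r)}$ satisfies
\begin{equation}\label{eq:decay}
\mu(L^{(r)})\ll r^\alpha.
\end{equation}

\subsection{Hausdorff measure}
Let $f$ satisfy \eqref{eq:gauge}. We normalize $f(1)=1$ and put $g(r):=r^{-\delta}f(r)$. Then $f$ is increasing and doubling, and
\begin{equation}\label{eq:g}
g(r)\le g(r')\le(r/r')^{\varepsilon_K}g(r)\qquad(0<r'\le r).
\end{equation}
We use the following form of the mass distribution principle.

\begin{lemma}\label{l:mdp}
Let $\nu$ be a non-zero finite measure carried by a compact set $C\subset\Sigma$. If $\nu[\omega]/f(\rho_\omega)\to0$ as $\rho_\omega\to0$, then $\cH^f(\pi C)=\infty$.
\end{lemma}

\begin{proof}
Using $\cS(r)$, we see that every set of diameter $r$ has $\pi_*\nu$-measure $o(f(r))$, uniformly as $r\to0$. Now sum over an arbitrary fine cover of $\pi C$.
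\end{proof}

For a bounded Borel function $w$ on $\Sigma$, define
\[
\|w\|_f:=\sup_\omega\frac1{f(\rho_\omega)}\Big|\int_{[\omega]}w\,d\PP\Big|.
\]
Separating the words with $\rho_\omega>\rho$ from the others gives
\begin{equation}\label{eq:norm}
\|w\|_f\le\frac{\|w\|_{L^1}}{f(\rho)}+\frac{\|w\|_\infty}{g(\rho)}\qquad(\rho>0).
\end{equation}

\subsection{Lattices}
Let $G=\mathrm{SL}_{d+1}(\R)$, and let $X$ be the space of unimodular lattices in $\R^{d+1}$, with its invariant probability measure $m_X$. Write $\Delta_0=\Z^{d+1}$, and let $\lambda_1(\Delta)$ be the length of a shortest non-zero vector of $\Delta$. The injectivity radius satisfies $\inj(\Delta)\gg\lambda_1(\Delta)^{d+1}$ \cite[Proposition 3.5]{KM}.

By Siegel's formula \cite{Siegel}, the mean number of non-zero lattice vectors in a Borel set $R$ is $\vol R$. The mean number of primitive ones is $\vol R/\zeta(d+1)$. We also need a standard bound for pairs.

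\begin{lemma}\label{l:rogers}
Let $R\subset\R^{d+1}$ be a Borel set and let $R'$ be a symmetric convex body. The mean number of pairs of lattice vectors $(\bv,\bv')$ with $\bv\in R$ primitive and $\bv'\in R'\setminus\R\bv$ is at most $\vol R\cdot\vol R'$.
\end{lemma}

\begin{proof}
For $d\ge2$, the mean number of all linearly independent pairs in $R\times R'$ equals $\vol R\cdot\vol R'$ by \cite{Rogers}.

For $d=1$, choose $\bv^*$ with $\det(\bv,\bv^*)=1$. The lattices with primitive vector $\bv$ are $\Z\bv+\Z(\bv^*+s\bv)$, $0\le s<1$. Unfolding the sum over $\bv$ turns $m_X$ into $\zeta(2)^{-1}d\bv\,ds$. For fixed $\bv$, the average over $s$ of the number of $\bv'$ is $\sum_{k\ne0}l(k)$, where $l(y)=\int_\R\one_{R'}(y\bv^*+t\bv)\,dt$. The function $l$ is even and non-increasing on $[0,\infty)$. So the sum is at most $\int l=\vol R'$.
\end{proof}

\section{Effective equidistribution on good branches}\label{s:branches}

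For $t>0$ and $\bx\in\R^d$, let
\[
a(t)=\begin{pmatrix}t^{1/(d+1)}I_d&0\\0&t^{-d/(d+1)}\end{pmatrix},\qquad
u(\bx)=\begin{pmatrix}I_d&\bx\\0&1\end{pmatrix}.
\]
For a smooth function $F$ on $X$, let $\|F\|_{C^\ell}$ be the sum of the suprema of its Lie derivatives of orders $0,\dots,\ell$, taken in a fixed basis.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{BHZ}}]\label{t:BHZ}
\leavevmode
\begin{enumerate}
\item If $\psi$ is non-increasing and $\sum\psi(q)^d=\infty$, then $\mu(W_d(\psi))=1$.
\item There are $\kappa\in(0,1]$ and $\ell\in\N$ such that, for all $t\ge1$, all $\Delta\in X$ and all smooth $F$,
\[
\Big|\int F(a(t)u(\bx)\Delta)\,d\mu(\bx)-\int F\,dm_X\Big|\ll\|F\|_{C^\ell}\inj(\Delta)^{-1}t^{-\kappa}.
\]
\end{enumerate}
\end{theorem}

We now fix the constants
\begin{equation}\label{eq:constants}
\gamma:=\frac{\kappa^2}{(2d+2)(\ell+1)},\quad\beta:=\frac\gamma8,\quad\xi:=\beta\gamma,\quad
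\varepsilon_K:=\min\Big\{\frac\xi{10},\frac{\alpha\gamma}{6d}\Big\}.
\end{equation}

Put $k_\omega=\operatorname{diag}(O_\omega,1)$ and $h_\omega=k_\omega^{-1}a(\rho_\omega^{-1})u(\mathbf b_\omega)$. These matrices have determinant $\pm1$, so they act on $X$ and preserve $m_X$. Direct multiplication gives
\begin{equation}\label{eq:cocycle}
a(t)u(\phi_\omega(\bx))=k_\omega a(t\rho_\omega)u(\bx)h_\omega.
\end{equation}
For $0<\sigma\le1$, let $U_\sigma$ be the set of $h\in G$ such that both $h-I$ and $h^{-1}-I$ have operator norm less than $\sigma$.

\begin{lemma}\label{l:sets}
Let $\Omega,\Omega'\subset X$ be Borel sets with $U_\sigma\Omega\subset\Omega'$. Let $t\rho_\omega\ge1$, and let $\nu$ be the image of $\mu_\omega$ under $\bx\mapsto a(t)u(\bx)\Delta_0$. Then
\[
\nu(\Omega)\le m_X(\Omega')+\mathcal E\qquad\text{and}\qquad m_X(\Omega)\le\nu(\Omega')+\mathcal E,
\]
where $\mathcal E\ll\sigma^{-\ell}\lambda_1(h_\omega\Delta_0)^{-(d+1)}(t\rho_\omega)^{-\kappa}$.
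\end{lemma}

\begin{proof}
Convolve the indicator of $U_{\sigma/3}\Omega$ with a smooth probability density supported in $U_{\sigma/3}$. Since $U_{\sigma/3}$ is symmetric and $U_{\sigma/3}^2\subset U_\sigma$, this gives $F$ with $\one_\Omega\le F\le\one_{\Omega'}$. The usual choice of density gives $\|F\|_{C^\ell}\ll\sigma^{-\ell}$. By \eqref{eq:cocycle}, it remains to apply Theorem~\ref{t:BHZ}(2) to $F(k_\omega\,\cdot)$, at time $t\rho_\omega$ and base point $h_\omega\Delta_0$.
\end{proof}

For real $Q\ge1$, set $D_Q:=Q^{-1-1/d}$ and
\begin{align*}
\Delta_Q(\bx)&:=a(D_Q^{-1})u(\bx)\Delta_0\\
&\phantom{:}=\big\{\big(Q^{1/d}(q\bx-\bp),\,q/Q\big):(\bp,q)\in\Z^{d+1}\big\}.
\end{align*}
A word $\omega$ with $\rho_\omega\ge D_Q$ is called \emph{$Q$-good} if
\[
\lambda_1(h_\omega\Delta_0)^{d+1}\ge(D_Q/\rho_\omega)^{\kappa/2},
\]
and \emph{$Q$-bad} otherwise. The empty word is always good, and any fixed word is $Q$-good for large $Q$. When $\omega$ is $Q$-good and $t=D_Q^{-1}$, the error in Lemma~\ref{l:sets} satisfies
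\begin{equation}\label{eq:error}
\mathcal E\ll\sigma^{-\ell}(D_Q/\rho_\omega)^{\kappa/2}\le\sigma^{-\ell}(D_Q/\rho_\omega)^{(\ell+1)\gamma}.
\end{equation}

\begin{lemma}\label{l:bad}
For $L\ge1$, the union of the cylinders of all $Q$-bad words with $\rho_\omega\ge LD_Q$ has $\PP$-measure $O(L^{-\gamma})$.
\end{lemma}

\begin{proof}
We first claim that, for all $t\ge1$ and $s>0$,
\begin{equation}\label{eq:nondiv}
\mu\{\bx:\lambda_1(a(t)u(\bx)\Delta_0)<s\}\ll s^\kappa.
\end{equation}
The set is empty if $s\le1/t$, and the claim is trivial if $s\ge1$. Otherwise, Lemma~\ref{l:sets} with $\sigma=1/2$ and Siegel's formula bound the measure by $O(s^{d+1}+t^{-\kappa})=O(s^\kappa)$.

Now let $\omega$ be $Q$-bad with $2^{-j-1}<\rho_\omega\le2^{-j}$. By \eqref{eq:cocycle}, every $\bx\in K_\omega$ satisfies
\[
\lambda_1(a(2^j)u(\bx)\Delta_0)\ll\lambda_1(h_\omega\Delta_0)\ll(2^jD_Q)^{\kappa/(2d+2)}.
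\]
By \eqref{eq:nondiv}, the union of these cylinders has measure $O((2^jD_Q)^\gamma)$. Sum over the $j\ge0$ with $2^jD_Q\le1/L$.
\end{proof}

\section{Rational counting and pair correlation}\label{s:counting}

For $Q\ge1$ and $\eta>0$, define
\[
A_Q(\eta):=\{\bx:\|q\bx\|\le\eta\text{ for some integer }Q\le q<2Q\}.
\]
Throughout this section we write
\[
V:=Q\eta^d,\qquad r:=\eta/Q=V^{1/d}D_Q.
\]

\subsection{Counting in one range}

\begin{lemma}\label{l:upper}
The following estimates hold.
\begin{enumerate}
\item If $\omega$ is $Q$-good, then $\mu_\omega(A_Q(\eta))\ll V+(D_Q/\rho_\omega)^\gamma$.
\item If $r\le1$, then the cylinders of the words $\omega\in\cS(r)$ with $K_\omega\cap A_Q(\eta)\ne\emptyset$ have total measure $O(V+Q^{-\gamma})$.
\item Every word $\omega$ satisfies $\mu_\omega(A_Q(\eta))\ll\big(r/\min\{\rho_\omega,D_Q\}\big)^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
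(1) The claim is trivial for $V>1$. By increasing $\eta$, we may therefore assume that $(D_Q/\rho_\omega)^\gamma\le V\le1$. Put $v=V^{1/d}$. If $\bx\in A_Q(\eta)$, then $\Delta_Q(\bx)$ has a non-zero vector in $R=[-v,v]^d\times[-2,2]$. For $\sigma=v/2$ we have $U_\sigma R\subset2R$. Lemma~\ref{l:sets}, Siegel's formula and \eqref{eq:error} give the bound $O(V+V^{-\ell}V^{\ell+1})=O(V)$.

(2) Each such $K_\omega$ lies in $A_Q(C\eta)$ for a constant $C$. Apply (1) to the empty word.

(3) Suppose first that $\rho_\omega\le D_Q$. We may assume $r\le\rho_\omega$. The simplex lemma \cite[Lemma 4]{KTV} says that the rational points with denominator less than $2Q$ in a ball of radius $c_dD_Q$ lie on one hyperplane, where $c_d>0$ depends only on $d$. Hence $K_\omega\cap A_Q(\eta)$ is covered by the $r$-neighbourhoods of $O(1)$ hyperplanes, and \eqref{eq:decay} gives the claim. If $\rho_\omega>D_Q$, then $\mu_\omega$ is an average of measures $\mu_{\omega'}$ with $\omega'\in\cS(D_Q)$, to which the first case applies.
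\end{proof}

For $c\in(1/2,1)$ and $\theta\in(0,1)$, let $B_Q(\eta)\subset A_Q(\eta)$ be the set of $\bx$ for which some primitive $(\bp,q)\in\Z^{d+1}$ satisfies
\begin{equation}\label{eq:annulus}
Q\le q<(1+\theta)Q,\qquad c\eta<|q\bx-\bp|<\sqrt c\,\eta.
\end{equation}
Put $c_*:=2^d(c^{d/2}-c^d)\theta/\zeta(d+1)$.

\begin{lemma}\label{l:annulus}
Fix $c$, $\theta$ and $\omega$. If $V\to0$ with $V\ge Q^{-\gamma/2}$, then
\[
\mu_\omega(B_Q(\eta))=(c_*+o(1))V.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $c$, $\theta$ and $\omega$. Note that $Q\to\infty$. Put $v=V^{1/d}$ and $\sigma=v^2$. We have $\bx\in B_Q(\eta)$ exactly when $\Delta_Q(\bx)$ has a primitive vector in
\[
R:=\{\by\in\R^d:cv<|\by|<\sqrt c\,v\}\times[1,1+\theta).
\]
Let $R^+$ be the $2\sigma$-neighbourhood of $R$, and let $R^-$ be the set of points whose $2\sigma$-neighbourhood lies in $R$. Then $U_\sigma R^-\subset R$, $U_\sigma R\subset R^+$, and $\vol R^\pm=(1+O(v))\vol R$.

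For small $v$, both sets lie in $[-2v,2v]^d\times[1/2,3]$. Two distinct primitive vectors in this box are linearly independent. So Siegel's formula and Lemma~\ref{l:rogers} show that the lattices with a primitive vector in $R^\pm$ have measure
\[
\vol R^\pm/\zeta(d+1)+O(V^2)=(c_*+o(1))V.
\]
Apply both inequalities of Lemma~\ref{l:sets}. By \eqref{eq:error}, the error is
\[
O(V^{-2\ell}Q^{-(\ell+1)\gamma})=O(Q^{-\gamma})=o(V).\qedhere
\]
\end{proof}

\subsection{Two independent approximations}

\begin{lemma}\label{l:pair}
Let $Q,Q'\ge1$, and suppose that
\[
V=Q\eta^d\in[Q^{-\beta},1],\qquad V'=Q'\eta'^d\in[Q'^{-\beta},1].
\]
Let $Z$ be the set of $\bx$ for which there are linearly independent $(\bp,q),(\bp',q')\in\Z^{d+1}$ with
\[
Q\le q<2Q,\quad|q\bx-\bp|\le\eta,\qquad Q'\le q'<2Q',\quad|q'\bx-\bp'|\le\eta'.
\]
Then $\mu(Z)\ll VV'+\max\{Q,Q'\}^{-\xi}$.
\end{lemma}

\begin{proof}
By symmetry we may assume $Q\le Q'$. We may also assume that $Q'$ is large.

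\smallskip\noindent
\textbf{Case I}: $Q'\le Q^{1+3\beta}$. Put $L=Q'/Q$, $v=V^{1/d}$ and $v'=(V'/L)^{1/d}$. For $\bx\in Z$, the lattice $\Delta_Q(\bx)$ has a linearly independent pair in $R\times R'$, where
\[
R=[-v,v]^d\times[-2,2],\qquad R'=[-v',v']^d\times[-2L,2L].
\]
These boxes have volumes $\asymp V$ and $\asymp V'$. Moreover,
\[
v\ge Q^{-\gamma},\qquad v'/L\ge V'/L^2\ge Q^{-8\beta}=Q^{-\gamma}.
\]
Thus $\sigma=Q^{-\gamma}/2$ satisfies $U_\sigma R\subset2R$ and $U_\sigma R'\subset2R'$. If a lattice has an independent pair in $2R\times2R'$, then by convexity the first vector can be taken primitive. Lemmas~\ref{l:rogers} and~\ref{l:sets}, with \eqref{eq:error}, give
\[
\mu(Z)\ll VV'+Q^{-\gamma}\le VV'+Q'^{-\xi}.
\]

\smallskip\noindent
\textbf{Case II}: $Q'>Q^{1+3\beta}$. Since $r\ge Q^{-\beta}D_Q$, we have
\[
D_{Q'}/r\le Q^{1+\beta}/Q'\le Q'^{-\beta}.
\]
Consider the words $\omega\in\cS(r)$ for which $K_\omega$ meets $A_Q(\eta)$. Their total mass is $O(V)$ by Lemma~\ref{l:upper}(2). The $Q'$-bad ones have total mass $O(Q'^{-\xi})$ by Lemma~\ref{l:bad}. Each of the others satisfies $\mu_\omega(A_{Q'}(\eta'))\ll V'+Q'^{-\xi}$ by Lemma~\ref{l:upper}(1). Since $Z\subset A_Q(\eta)\cap A_{Q'}(\eta')$, the result follows.
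\end{proof}

\section{Proofs of Theorems~\ref{t:jarnik} and~\ref{t:exact}}\label{s:proof}

Put $\Psi(Q,\eta):=\eta^dg(\eta/Q)$. Then $S(\psi,f)=\sum_q\Psi(q,\psi(q))$, and $Q\Psi(Q,\eta)=Vg(r)$ in the notation of Section~\ref{s:counting}. By \eqref{eq:g} and the bound $\varepsilon_K\le1/10$,
\begin{equation}\label{eq:Psi}
\Psi(Q',\eta')\le\Big(\frac{Q'}Q\Big)^{1/2}\Big(\frac{\eta'}\eta\Big)^{1/2}\Psi(Q,\eta)\qquad(Q\le Q',\ \eta'\le\eta).
\end{equation}
Ranges in which $V$ is very small contribute little to the series. Indeed, if $V\le Q^{-\xi/2}$, then $VQ^{-2}\le r\le1$, so
\begin{equation}\label{eq:small}
Vg(r)\le V^{1-\varepsilon_K}Q^{2\varepsilon_K}\le Q^{-\xi/4}.
\end{equation}

\subsection{The convergence case}\label{ss:conv}
Suppose that $S(\psi,f)<\infty$. For $Q=2^n$, choose $\eta\ge\psi(Q)$ so that $V=\max\{Q\psi(Q)^d,Q^{-\gamma}\}$. For large $n$, Lemma~\ref{l:upper}(2) covers $K\cap A_Q(\eta)$ by $O(Vr^{-\delta})$ sets of diameter $O(r)$. The sum of $f$ over the diameters of these sets is $O(Vg(r))$. By \eqref{eq:Psi} and \eqref{eq:small},
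\[
Vg(r)\ll\sum_{Q/2<q\le Q}\Psi(q,\psi(q))+Q^{-\xi/4},
\]
which is summable in $n$. Every point of $K\cap W_d(\psi)$ is covered for infinitely many $n$. Hence $\cH^f(K\cap W_d(\psi))=0$.

\subsection{Points with a single approximation}
Until the proof of Theorem~\ref{t:exact} is complete, assume that
\[
\sum_q\psi(q)^d<\infty,\qquad S(\psi,f)=\infty.
\]
It follows that $g(r)\to\infty$ as $r\to0$. By monotonicity, the numbers
\[
V'_m:=\max\{2^m\psi(2^m)^d,\,2^{-\beta m}\}
\]
are summable. Write $\Theta_M:=\sum_{m\ge M}V'_m$.

Fix $c\in(1/2,1)$, and choose $\theta=\theta(c)\in(0,1)$ with $\lambda:=(1+\theta)^2c^{1/4}<1$. In this subsection and the next, implied constants may depend on $c$. Define
\begin{gather*}
Q_n=(1+\theta)^n,\qquad\eta_n=\psi(\lceil Q_n\rceil),\\
V_n=Q_n\eta_n^d,\qquad r_n=\eta_n/Q_n,\qquad s_n=V_ng(r_n).
\end{gather*}
Then $V_n\to0$ and $r_{n+1}\le r_n/(1+\theta)$. Let $\cN$ be the set of $n$ such that
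\[
\eta_{n+1}\ge\sqrt c\,\eta_n\qquad\text{and}\qquad Q_n^{-\xi/2}\le V_n\le1.
\]

\begin{lemma}\label{l:slow}
We have $\sum_{n\in\cN}s_n=\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:Psi}, the terms of $S(\psi,f)$ with $Q_n\le q<Q_{n+1}$ sum to $O(s_n)$. So $\sum_ns_n=\infty$. Call $n$ \emph{slow} if $\eta_{n+1}\ge\sqrt c\,\eta_n$. Again by \eqref{eq:Psi}, we always have $s_{n+1}\le4s_n$, and $s_{n+1}\le\lambda s_n$ if $n$ is not slow. Therefore
\[
(1-\lambda)\sum_{n\le N}s_n\le s_0+4\sum_{n\le N,\ n\text{ slow}}s_n,
\]
and the sum over slow $n$ diverges. By \eqref{eq:small}, the indices with $V_n<Q_n^{-\xi/2}$ contribute a finite amount.
\end{proof}

Fix $M$ with $\Theta_M\le1$, and let $\cN_M=\{n\in\cN:Q_n\ge2^M\}$. For $n\in\cN_M$, put
\[
\widetilde Y_n:=\pi^{-1}B_{Q_n}(\eta_n),\qquad R_n:=V_n^{-2/\gamma}D_{Q_n}.
\]
Let $Y_n$ be the set of sequences in $\widetilde Y_n$ that satisfy the following two conditions, where $\bx$ is the image of the sequence under $\pi$.
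\begin{enumerate}
\item[(a)] No prefix $\omega$ with $\rho_\omega\ge R_n$ is $Q_n$-bad.
\item[(b)] All integer solutions $(\bp',q')$ of
\begin{equation}\label{eq:solution}
|q'\bx-\bp'|\le\psi(q'),\qquad q'\ge2^M,
\end{equation}
are proportional.
\end{enumerate}
For such an $\bx$, the primitive vector $(\bp,q)$ in \eqref{eq:annulus} satisfies
\begin{equation}\label{eq:exact}
Q_n\le q<Q_{n+1},\qquad c\psi(q)<|q\bx-\bp|<\psi(q),
\end{equation}
because $\sqrt c\,\eta_n\le\eta_{n+1}\le\psi(q)\le\eta_n$. For $k\ge2$, we have $k|q\bx-\bp|>\psi(q)\ge\psi(kq)$. Hence $(\bp,q)$ is the \emph{only} solution of \eqref{eq:solution}. In particular, the sets $Y_n$ are pairwise disjoint.

We bound the mass removed by (a) using Lemma~\ref{l:bad}. For (b) we use Lemma~\ref{l:pair} with $Q'=2^m$ and $V'=V'_m$, for each $m\ge M$. This gives
\begin{equation}\label{eq:loss}
\begin{split}
\PP(\widetilde Y_n\setminus Y_n)&\ll V_n^2+\sum_{m\ge M}\big(V_nV'_m+\max\{Q_n,2^m\}^{-\xi}\big)\\
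&\ll(\Theta_M+o(1))V_n
\end{split}
\end{equation}
as $n\to\infty$ in $\cN_M$. In the last step we used $Q_n^{-\xi}\log Q_n=o(V_n)$.

\begin{lemma}\label{l:frostman}
For every finite set $J\subset\cN_M$ and every word $\omega$,
\[
\sum_{n\in J}g(r_n)\,\PP(Y_n\mid[\omega])\ll g(\rho_\omega)+\sum_{n\in J}s_n.
\]
The implied constant does not depend on $M$, $J$ or $\omega$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_\omega$, and split $J$ into three parts.

\smallskip\noindent
\textbf{Case I}: $\rho\ge R_n$. If $\omega$ is $Q_n$-bad, then $Y_n\cap[\omega]$ is empty. Otherwise, Lemma~\ref{l:upper}(1) gives $\PP(Y_n\mid[\omega])\ll V_n+V_n^2$. So each of these terms is $O(s_n)$.

\smallskip\noindent
\textbf{Case II}: $r_n\le\rho<R_n$. We use Lemma~\ref{l:upper}(3). If $\rho\le D_{Q_n}$, it bounds $\PP(Y_n\mid[\omega])$ by $O((r_n/\rho)^\alpha)$. If $\rho>D_{Q_n}$, it gives the bound $O(V_n^{\alpha/d})$. In the latter case $\rho/r_n\le R_n/r_n\le V_n^{-3/\gamma}$, so $V_n^{\alpha/d}\le(r_n/\rho)^{\alpha\gamma/(3d)}$. By \eqref{eq:constants}, in both cases
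\[
\PP(Y_n\mid[\omega])\ll(r_n/\rho)^{2\varepsilon_K}.
\]
By \eqref{eq:g}, these terms contribute at most a constant times
\[
g(\rho)\sum_{n:\,r_n\le\rho}(r_n/\rho)^{\varepsilon_K}\ll g(\rho),
\]
since the $r_n$ decrease geometrically.

\smallskip\noindent
\textbf{Case III}: $\rho<r_n$. Here $g(r_n)\le g(\rho)$. As the sets $Y_n$ are disjoint, these terms sum to at most $g(\rho)$.
\end{proof}

\subsection{The inductive step}
For integers $1\le N<N'$, define
\[
\cG_N:=\pi^{-1}\{\bx:\|q\bx\|>\psi(q)\text{ for all }q\ge N\}.
\]
Let $\cU(c,N,N')$ be the preimage under $\pi$ of the set of $\bx$ such that
\begin{align*}
&\|q\bx\|>c\psi(q)\quad\text{for all }N\le q<N',\\
&\|q\bx\|<\psi(q)\quad\text{for some }q\ge N.
\end{align*}
This is an open subset of $\Sigma$. The next proposition inserts one more approximation at an arbitrarily small cost in norm.

\begin{proposition}\label{p:step}
Let $O\subset\Sigma$ be open, and let $w\ge0$ be a bounded Borel function vanishing outside $O\cap\cG_N$. For every $c\in(1/2,1)$ and $\varepsilon>0$, there are $N'>N$ and a bounded Borel function $w'\ge0$ such that $\|w'-w\|_f<\varepsilon$ and $w'$ vanishes outside a compact subset of
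\[
O\cap\cU(c,N,N')\cap\cG_{N'}.
\]
\end{proposition}

\begin{proof}
We may assume that $w\le1$ and $\varepsilon<1$. It is enough to obtain $\|w'-w\|_f\ll\varepsilon$. We make four choices, in the following order.

First, choose $\rho\in(0,1)$ with $g(\rho)>1/\varepsilon$, and put $\varepsilon'=\varepsilon f(\rho)$. Second, choose $M$ with $2^M\ge N$ and $\Theta_M<\varepsilon'$. The function $w$ vanishes outside the open set
\[
O':=O\cap\pi^{-1}\{\bx:\|q\bx\|>\psi(q)\text{ for }N\le q<2^M\}.
\]
Third, choose a locally constant function $\bar w:\Sigma\to[0,1]$ that vanishes outside $O'$ and satisfies $\|w-\bar w\|_{L^1}<\varepsilon'$. Fourth, use Lemma~\ref{l:slow} to choose a finite set $J\subset\cN_M$ with
\[
s_J:=\sum_{n\in J}s_n>1/\varepsilon
\]
and with $\min J$ as large as required below. Define
\[
\chi:=\frac1{c_*s_J}\sum_{n\in J}g(r_n)\one_{Y_n}=\sum_{n\in J}\frac{s_n}{s_J}\cdot\frac{\one_{Y_n}}{c_*V_n}.
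\]
We claim that $\|\bar w\chi-w\|_f\ll\varepsilon$.

If $\rho_\omega\le\rho$, then Lemma~\ref{l:frostman} gives
\[
\frac1{f(\rho_\omega)}\int_{[\omega]}(\bar w\chi+w)\,d\PP\ll\frac1{g(\rho_\omega)}+\frac1{s_J}\le2\varepsilon.
\]
Only finitely many words have $\rho_\omega>\rho$. To treat them, define $\widetilde\chi$ in the same way as $\chi$, with $\widetilde Y_n$ in place of $Y_n$. By Lemma~\ref{l:annulus}, the average of $\widetilde\chi$ over any fixed cylinder tends to $1$ as $\min J\to\infty$. Since $\bar w$ is locally constant, for large $\min J$ we have
\[
\Big|\int_{[\omega]}\bar w(\widetilde\chi-1)\,d\PP\Big|<\varepsilon'\qquad\text{whenever }\rho_\omega>\rho.
\]
By \eqref{eq:loss}, we also have $\|\widetilde\chi-\chi\|_{L^1}\ll\varepsilon'$ for large $\min J$. Thus, for these words,
\[
\Big|\int_{[\omega]}(\bar w\chi-w)\,d\PP\Big|\ll\varepsilon'\le\varepsilon f(\rho_\omega).
\]
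This proves the claim.

Take an integer $N'>\max_{n\in J}Q_{n+1}$. Where $\bar w\chi\ne0$, the sequence lies in $O'\cap Y_n$ for some $n\in J$. Its image $\bx$ then has exactly one solution of $|q\bx-\bp|\le\psi(q)$ with $q\ge N$, and that solution satisfies \eqref{eq:exact}. So $\bar w\chi$ vanishes outside $O\cap\cU(c,N,N')\cap\cG_{N'}$. By inner regularity and \eqref{eq:norm}, restricting $\bar w\chi$ to a suitable compact subset of this set changes it by less than $\varepsilon$ in norm. This restriction is $w'$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:exact}]
By Lemma~\ref{l:upper}(1), we have $\PP(\Sigma\setminus\cG_{2^M})\ll\Theta_M$. So there is $N_0$ with $\PP(\cG_{N_0})>0$. Put
\[
w_0=\one_{\cG_{N_0}}/\PP(\cG_{N_0}),\qquad C_0=\Sigma,
\]
and fix numbers $c_k\in(1/2,1)$ increasing to $1$.

Suppose that $C_{k-1}$ is open and closed, and that $w_{k-1}$ vanishes outside $C_{k-1}\cap\cG_{N_{k-1}}$. Apply Proposition~\ref{p:step} with $c=c_k$ and $\varepsilon=2^{-k-1}$, and call the output $N_k$ and $w_k$. A compact subset of an open set in $\Sigma$ is contained in a finite union of cylinders inside that open set. Hence there is an open and closed set
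\[
C_k\subset C_{k-1}\cap\cU(c_k,N_{k-1},N_k)
\]
such that $w_k$ vanishes outside $C_k\cap\cG_{N_k}$. This completes the induction.

Since $\|w_k-w_{k-1}\|_f<2^{-k-1}$, the limits
\[
\nu[\omega]:=\lim_{k\to\infty}\int_{[\omega]}w_k\,d\PP
\]
exist. They define a finite measure of mass at least $1/2$, carried by the compact set $C=\bigcap_kC_k$. For every $k$ and every $\omega$,
\[
\frac{\nu[\omega]}{f(\rho_\omega)}\le\frac{\|w_k\|_\infty}{g(\rho_\omega)}+2^{-k-1}.
\]
So the left side tends to $0$ as $\rho_\omega\to0$, and Lemma~\ref{l:mdp} gives $\cH^f(\pi C)=\infty$.

Finally, let $\bx\in\pi C$. For every $k$, some $q\ge N_{k-1}$ satisfies $\|q\bx\|<\psi(q)$, and all $q\ge N_{k-1}$ satisfy $\|q\bx\|>c_k\psi(q)$. Hence $\bx\in E_d(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:jarnik}]
The convergence case was proved in Section~\ref{ss:conv}. Suppose that $S(\psi,f)=\infty$. If $\sum\psi(q)^d<\infty$, then Theorem~\ref{t:exact} shows that both sides of the asserted equality are infinite.

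Otherwise, $\mu(W_d(\psi))=1$ by Theorem~\ref{t:BHZ}(1). Let $g_0=\lim_{r\to0}g(r)\in[1,\infty]$. If $g_0$ is finite, then $\cH^f=g_0\cH^\delta$. If $g_0$ is infinite, then every set of positive $\cH^\delta$-measure has infinite $\cH^f$-measure. In either case $\cH^f(K\cap W_d(\psi))=\cH^f(K)$.
\end{proof}

\section{Proof of Theorem~\ref{t:large}}\label{s:large}

Since $E$ is closed and proper, there is a real continuous function on $\T^d$ that has mean zero and equals $3$ on $E$. Taking a Fej\'er mean, we obtain a real trigonometric polynomial
\[
T(\bx)=\sum_{0<|\bn|\le H}\widehat T(\bn)e^{2\pi i\bn\cdot\bx}
\]
and a number $r_0>0$ such that $T\ge1$ on the $r_0$-neighbourhood of $E$. Put $A:=\max\{2,\sum_\bn|\widehat T(\bn)|\}$. After replacing $b$ by a power, we may assume that $b>2H$.

\begin{proposition}\label{p:count}
Let $\tau>b$ and $\varepsilon>0$. The number of pairs $(\bp,q)$ with
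\[
Q\le q<2Q,\qquad\bp\in(\Z/q\Z)^d,\qquad\operatorname{dist}(\bp/q,E)\le Q^{-1-\tau}
\]
is $O_{E,\tau,\varepsilon}\big(Q^{d+2\log A/\log\tau+\varepsilon}\big)$.
\end{proposition}

\begin{proof}
Let $Q$ be large, and set
\[
N=\Big\lfloor\frac{\tau\log Q}{\log b}\Big\rfloor,\qquad k=\Big\lceil\frac{\log Q}{\log\tau}\Big\rceil.
\]
Since $\tau>b$, we have $N/k\ge\tau$, and therefore $\binom Nk\ge(N/k)^k\ge Q$. For $J\subset\{0,\dots,N-1\}$, put $T_J(\bx)=\prod_{j\in J}T(b^j\bx)$. Define
\[
F:=\bigg(\binom Nk^{-1}\sum_{\#J=k}T_J\bigg)^2\ge0.
\]
We use three properties of $F$.

First, suppose that $\operatorname{dist}(\bx,E)\le Q^{-1-\tau}$. By the invariance of $E$, we have $\operatorname{dist}(b^j\bx,E)\le1/Q<r_0$ for every $j<N$. Hence $F(\bx)\ge1$.

Second, the Fourier $\ell^1$ norm is submultiplicative, so $\sum_\bn|\widehat F(\bn)|\le A^{2k}$. All frequencies of $F$ have norm at most $2b^N\le2Q^\tau$.

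Third, since $b>2H$, an integer vector has at most one representation $\sum_{j<N}b^j\bn_j$ with $\bn_j\in\Z^d$ and $|\bn_j|\le H$. For a frequency of $T_J$, the digit $\bn_j$ is non-zero exactly when $j\in J$. Distinct $T_J$ are therefore orthogonal. As $|T_J|\le A^k$, it follows that
\[
\widehat F(\mathbf 0)\le A^{2k}\binom Nk^{-1}\le\frac{A^{2k}}Q.
\]

By the first property, the number of pairs is at most
\[
\sum_{Q\le q<2Q}\ \sum_{\bp\bmod q}F(\bp/q)=\sum_{Q\le q<2Q}q^d\sum_{\bn\in q\Z^d}\widehat F(\bn).
\]
By the third property, the frequency $\bn=\mathbf 0$ contributes $O(Q^dA^{2k})$. The divisor bound shows that a non-zero frequency of $F$ lies in $q\Z^d$ for $O_{\tau,\varepsilon}(Q^\varepsilon)$ values of $q$. So, by the second property, the remaining frequencies contribute $O_{\tau,\varepsilon}(Q^{d+\varepsilon}A^{2k})$. Finally, $A^{2k}\le A^2Q^{2\log A/\log\tau}$.
\end{proof}

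\begin{proof}[Completion of the proof of Theorem~\ref{t:large}]
Let $\tau>b$. For infinitely many $Q=2^n$, each point of $E\cap W_d(\tau)$ lies within $Q^{-1-\tau}$ of a point $\bp/q$ counted in Proposition~\ref{p:count}. Summing over $n$ shows that $\cH^s(E\cap W_d(\tau))=0$ whenever
\[
(1+\tau)s>d+\frac{2\log A}{\log\tau}.
\]
This proves the theorem with $C=2\log A$.
\end{proof}

\end{document}
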